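\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[all]{xy}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\ord}{\mathrm{ord}}

\begin{document}

\title[Fibrations of $K$-trivial varieties in positive characteristic]{Fibrations of $K$-trivial varieties and the Demailly--Peternell--Schneider questions in positive characteristic}
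\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If a complex projective manifold with nef anticanonical divisor is fibered over a manifold $Y$, then $\kappa(Y)\le 0$ and $-K_Y$ is pseudoeffective. These theorems answer two questions of Demailly, Peternell and Schneider. We prove that both fail in every positive characteristic, already for flat fibrations with integral fibers whose total space has trivial canonical bundle. In every positive characteristic, we also construct a smooth projective variety with trivial canonical bundle that is separably fibered over a terminal variety with ample canonical divisor.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Images of varieties with nef anticanonical divisor}

A guiding principle in the classification of algebraic varieties is that positivity of the anticanonical divisor passes from the total space of a fibration to its base. Here a \emph{fibration} is a surjective morphism $f\colon X\to Y$ of normal projective varieties with $f_*\OO_X=\OO_Y$. The following questions, which go back to Demailly, Peternell and Schneider \cite{DPS93, DPS01}, make the principle precise.

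\begin{question}\label{que}
Let $X$ be a smooth projective variety with $-K_X$ nef, and let $f\colon X\to Y$ be a fibration onto a smooth variety.
\begin{enumerate}
\item Is the Kodaira dimension of $Y$ at most zero?
\item Is $-K_Y$ pseudoeffective?
\end{enumerate}
\end{question}

They were asked over the complex numbers, where both answers are positive, by Q.~Zhang \cite{Zh05} and M.~Chen--Q.~Zhang \cite{CZ13}. In characteristic $p>0$, Ejiri \cite{Ej19} gave a positive answer when the geometric generic fiber is $F$-pure. The fibers of a morphism between smooth varieties can be much more singular than that. Nevertheless, Ejiri and Patakfalvi \cite{EP23} proved, with no assumption on fibers, that the Albanese morphism of $X$ is surjective. In particular, both answers are positive in every characteristic when $Y$ is a curve.

The goal of this paper is to answer Question~\ref{que} in positive characteristic. From now on, we work over an algebraically closed field $k$ of characteristic $p>0$.

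\subsection{Hypersurface bundles over inseparable quotients}

Our examples are built from the hypersurface
\begin{equation}\label{eq-Phi}
\Phi:=\left\{x_0w^p=x_1^{p+1}+\dots+x_{p-1}^{p+1}\right\}\subset\PP^p .
\end{equation}
It is integral, has trivial dualizing sheaf, and has exactly one singular point. It is a cuspidal cubic for $p=2$, and it is normal for $p\ge 3$.

We twist $\Phi$ by an \emph{additive triple} $(W,N,\delta)$. This consists of a smooth projective variety $W$, a line bundle $N$, and a twisted vector field $\delta\in H^0(W,T_W\otimes N^{p+1})$ whose $p$-th power vanishes in suitable trivializations of $N$. The triple is \emph{free} if $\delta$ has no zeros, and \emph{unimodular} if $\omega_W\otimes N^{p(p-1)}$ has a generator preserved by $\delta$ (see Definition~\ref{def-triple}). The line bundle $N$ descends to a line bundle $N_V$ on the quotient $V$ of $W$ by $\delta$.

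\begin{theorem}\label{thm-bundle}
Let $(W,N,\delta)$ be a free additive triple with quotient $V$. Then $V$ is smooth, and there is a flat fibration $\phi\colon X\to V$ such that
\begin{enumerate}
\item the variety $X$ is smooth, and every closed fiber of $\phi$ is isomorphic to $\Phi$;
\item we have $\omega_X\simeq\phi^*(\omega_V\otimes N_V^{1-p})$.
\end{enumerate}
If the triple is also unimodular, then $\omega_V\simeq N_V^{p-1}$ and $\omega_X\simeq\OO_X$.
\end{theorem}

Thus any positivity of $N$ is seen by the canonical bundle of $V$, while it cancels out on $X$.

\subsection{The counterexamples}

We first apply Theorem~\ref{thm-bundle} with $V$ a family of supersingular abelian varieties over a projective space.

\begin{theorem}\label{thm-smooth}
Let $e\ge 1$ be an integer and let $m=p(p-1)e-1$. There is a flat fibration $f\colon X\to Y$ between smooth projective varieties, with all closed fibers isomorphic to $\Phi$, such that $\omega_X\simeq\OO_X$, while $\omega_Y$ is globally generated and $\kappa(Y)=m$.

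In particular, both parts of Question~\ref{que} have a negative answer in every positive characteristic.
\end{theorem}

If we allow $Y$ the singularities of the minimal model program, then it can even be of general type. This is our main result.

\begin{theorem}\label{thm-main}
There is a fibration $f\colon X\to Y$ with $\dim Y>0$ such that
\begin{enumerate}
\item the variety $X$ is smooth, and $\omega_X\simeq\OO_X$;
\item the variety $Y$ is $\QQ$-factorial and terminal, and $K_Y$ is ample;
\item the general fiber of $f$ is the product of $\Phi$ with an abelian variety. In particular, it is integral and $f$ is separable.
\end{enumerate}
\end{theorem}

The base is the quotient of a projective space by a twisted vector field. This vector field has zeros, so Theorem~\ref{thm-bundle} does not apply to it. We remove the zeros by letting it also act on an abelian variety, which leaves all the canonical degrees unchanged. We do not know whether $Y$ can be taken smooth in Theorem~\ref{thm-main}.

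Finally, ampleness of $-K_X$ does not rescue the second part of Question~\ref{que}.

\begin{theorem}\label{thm-fano}
There is a flat fibration from a smooth Fano variety onto a smooth projective variety whose anticanonical divisor is not pseudoeffective.
\end{theorem}

Theorem~\ref{thm-smooth} also shows that subadditivity of the Kodaira dimension fails for smooth varieties with trivial canonical bundle (see Corollary~\ref{cor-iitaka}).

\subsection{Relation to other work}

\subsubsection{Raynaud's surfaces}
Negative relative canonical bundles on smooth total spaces go back to Raynaud's surfaces over Tango curves \cite{Ra78}, which Mukai generalized to higher dimension \cite{Mu13}. Theorem~\ref{thm-bundle} is a variant of their construction, with a fiber chosen to have trivial dualizing sheaf for every $p$. Cascini, Ejiri, Koll\'ar and L.~Zhang \cite{CEKZ21} used fiber products of such surfaces to disprove subadditivity of the Kodaira dimension, and Benozzo \cite{Be22} obtained counterexamples to its anticanonical analogue in characteristics $2$ and $3$. Those varieties map onto curves of genus at least two. By \cite{EP23}, none of their smooth projective models has nef anticanonical divisor.

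\subsubsection{Moret-Bailly families}
The base in Theorem~\ref{thm-smooth} is a version of Moret-Bailly's pencil of abelian surfaces \cite{MB81}. Such families over projective spaces were studied by R\"ossler and Schr\"oer \cite{RS22}. They are inseparable quotients of varieties with nef anticanonical divisor, so they already show that Question~\ref{que} should not be asked for arbitrary surjective morphisms. The new point is that they can be dominated by a separable fibration. Making an infinitesimal action free by adding an abelian factor is a classical device, used for instance by Bombieri and Mumford \cite{BM76}.

\subsubsection{Images of Fano varieties}
In characteristics $2$ and $3$, Tanaka \cite{Ta20} constructed Mori fiber spaces of klt pairs with pathological bases. The varieties in Theorem~\ref{thm-fano} are varieties of unseparated flags in the sense of Haboush and Lauritzen \cite{HL93}. Fano varieties of this kind were used by Totaro \cite{To19} to violate Kodaira vanishing.

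\subsection{Structure of the paper}
Section~\ref{sec-prel} collects what we need about quotients by vector fields. Theorem~\ref{thm-bundle} is proved in Section~\ref{sec-bundle}. We construct two series of additive triples in Section~\ref{sec-cons}, and prove Theorems~\ref{thm-smooth}, \ref{thm-main} and~\ref{thm-fano} in Section~\ref{sec-app}.

\section{Preliminaries}\label{sec-prel}

\subsection{Notations}
Varieties are integral. \emph{Local coordinates} on a smooth variety are regular functions on an open set whose differentials form a basis of the cotangent bundle. A normal variety $Y$ with $K_Y$ $\QQ$-Cartier is \emph{terminal} if every exceptional prime divisor on every normal proper birational model of $Y$ has positive discrepancy. If $Y$ is moreover projective with $K_Y$ ample, then any smooth projective variety birational to $Y$ is of general type.

\subsection{Quotients by foliations}
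By a \emph{foliation} on a normal variety $W$ we mean a saturated subsheaf $\cF\subset T_W$ of rank one that is closed under $p$-th powers. The functions killed by $\cF$ form the structure sheaf of a normal variety $V$. The quotient map $q\colon W\to V$ is finite and purely inseparable of degree $p$, and we identify the underlying topological spaces. Since $\OO_W^p\subset\OO_V$, the variety $V$ is projective if $W$ is, and $\QQ$-factorial if $W$ is smooth.

We use the following result of Rudakov--Shafarevich \cite{RS76} and Ekedahl \cite{Ek87}.

\begin{proposition}\label{pro-can}
Assume that $W$ is smooth of dimension $n$ and that $\cF$ is a subbundle of $T_W$. Then $V$ is smooth, and there is an isomorphism
\begin{equation}\label{eq-can}
q^*\omega_V\simeq\omega_W\otimes\cF^{1-p}
\end{equation}
compatible with restriction to open subsets. Locally, there are coordinates $y_1,\dots,y_n$ on $W$ such that $y_1^p,y_2,\dots,y_n$ are coordinates on $V$. For any such coordinates, \eqref{eq-can} is given by
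\[
d(y_1^p)\wedge dy_2\wedge\dots\wedge dy_n\longmapsto (dy_1\wedge\dots\wedge dy_n)\otimes(\partial/\partial y_1)^{\otimes(1-p)}.
\]
\end{proposition}

Let us recall why the local formula does not depend on the coordinates. For a second system $y'$, set $\lambda=\partial y_1'/\partial y_1$ and $J=\det(\partial y_a'/\partial y_b)_{a,b\ge 2}$. The form on $V$ is multiplied by $\lambda^pJ$, the form on $W$ by $\lambda J$, and the generator of $\cF$ by $\lambda^{-1}$.

\subsection{Additive triples}

\begin{definition}\label{def-triple}
An \emph{additive triple} $(W,N,\delta)$ consists of a smooth projective variety $W$, a line bundle $N$ with chosen generators $e_i$ on the members $W_i$ of an open cover, and a non-zero section $\delta\in H^0(W,T_W\otimes N^{p+1})$. Writing $e_j=g_{ij}e_i$ and $\delta=\delta_i\otimes e_i^{p+1}$, we require that
\[
\delta_i^p=0\quad\text{and}\quad\delta_i(g_{ij})=0\quad\text{for all }i,j.
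\]
The triple is \emph{free} if $\delta$ vanishes nowhere. It is \emph{unimodular} if $\omega_W\otimes N^{p(p-1)}$ has a nowhere vanishing global section which, on some non-empty $W_i$, has the form $\eta\otimes e_i^{p(p-1)}$ with Lie derivative $\Lie_{\delta_i}\eta=0$.
\end{definition}

Since $\delta_i=g_{ij}^{p+1}\delta_j$, the vector fields $\delta_i$ define a foliation. Its quotient $V$ is called the \emph{quotient} of the triple. The $g_{ij}$ are units on open sets of $V$, so they define a line bundle $N_V$ with $q^*N_V=N$.

\begin{lemma}\label{lem-slice}
Let $(W,N,\delta)$ be an additive triple with quotient $V$.
\begin{enumerate}
\item Near any closed point of $W_i$ where $\delta$ does not vanish, there is a regular function $t$ with $\delta_i(t)=1$.
\item Let $t$ be a regular function on an open set $U\subset W_i$ with $\delta_i(t)=1$, and let $h=t^p$. Then, over $U$, we have $\OO_W\simeq\OO_V[T]/(T^p-h)$ via $T\mapsto t$, the variety $V$ is smooth, and the one-form $dh$ on $V$ has no zeros.
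\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose a function $x$ vanishing at the point, with $\delta_i(x)$ a unit. By the Leibniz rule, $u:=\delta_i^{p-1}(x^{p-1})$ is congruent to $(p-1)!\,\delta_i(x)^{p-1}$ modulo $x$, so it is a unit. As $\delta_i(u)=0$, we can take $t=\delta_i^{p-2}(x^{p-1})/u$.

(2) If a function $a$ is killed by $\delta_i^{j+1}$, with $0\le j\le p-1$, then $a-\delta_i^j(a)t^j/j!$ is killed by $\delta_i^j$. By descending induction, $1,t,\dots,t^{p-1}$ generate $\OO_W$ over $\OO_V$. Applying powers of $\delta_i$ to a linear relation shows that they form a basis. In particular, $q$ is faithfully flat over $U$, so $V$ is smooth there. Now $W$ is locally the smooth hypersurface $\{T^p=h\}$ in $V\times\mathbb{A}^1$, and the differential of $T^p-h$ is $-dh$. Hence $dh$ has no zeros.
\end{proof}

\subsection{Singularities of quotients}
At the zeros of the vector field, we use the following criterion. Discrepancies of quotients by foliations are studied systematically in \cite{Po23}; we give a direct proof of what we need.

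\begin{lemma}\label{lem-terminal}
Let $Z$ be a smooth variety and let $\cF$ be a foliation on $Z$, with quotient $Y$. Let $I\subset\OO_Z$ be the ideal generated by $\theta(\OO_Z)$, where $\theta$ is a local generator of the line bundle $\cF$. Assume that, at every closed point of its zero locus, $I$ contains $p+1$ functions with linearly independent differentials. Then $Y$ is $\QQ$-factorial and terminal.
\end{lemma}

\begin{proof}
We already noted that $Y$ is $\QQ$-factorial. Let $Y'\to Y$ be a proper birational morphism with $Y'$ normal, and let $E'\subset Y'$ be an exceptional prime divisor. The normalization $Z'$ of $Y'$ in $k(Z)$ is proper and birational over $Z$, and $Y'$ is its quotient by the induced foliation $\cF'$. Let $E\subset Z'$ be the prime divisor over $E'$. It is exceptional over $Z$. At its generic point, $Z'$ is smooth and $\cF'$ is a subbundle.

We work near a closed point of the center of $E$ on $Z$. Let $\eta$ and $\theta$ generate $\omega_Z$ and $\cF$, and let $a$ and $b$ be their orders along $E$ as rational sections of $\omega_{Z'}$ and $\cF'$. Take $r>0$ with $rK_Y$ Cartier. Since \eqref{eq-can} holds on $Z$ outside a subset of codimension at least two, it sends a local generator of $\OO_Y(rK_Y)$ to a unit times $(\eta\otimes\theta^{\otimes(1-p)})^{\otimes r}$. Applying \eqref{eq-can} at the generic point of $E$, we see that the discrepancy of $E'$ is a positive multiple of $a-(p-1)b$.

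Set $\mu=\ord_E(I)$. For any regular function $y$ on $Z$, we have $\ord_E(\theta(y))\ge b$, so $b\le\mu$. If $\mu=0$, then $a-(p-1)b\ge a>0$, because $Z$ is smooth and $E$ is exceptional. If $\mu>0$, we can choose local coordinates $y_1,\dots,y_n$ on $Z$ with $y_1,\dots,y_{p+1}\in I$. For $l\le p+1$, write $y_l=\pi^\mu u_l$, where $\pi$ is a local equation of $E$ and $u_l$ is regular along $E$. Then
\[
dy_l=\pi^\mu\left(du_l+\mu u_l\,\frac{d\pi}{\pi}\right).
\]
As $d\pi\wedge d\pi=0$, we get $a\ge(p+1)\mu-1$. Hence $a-(p-1)b\ge 2\mu-1>0$.
\end{proof}

\section{The hypersurface bundle of an additive triple}\label{sec-bundle}

In this section, we fix a free additive triple $(W,N,\delta)$ with quotient $q\colon W\to V$. We begin with the fiber.

\begin{lemma}\label{lem-Phi}
The hypersurface $\Phi$ of \eqref{eq-Phi} is integral, has trivial dualizing sheaf, and has exactly one singular point. It is normal if $p\ge3$.
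\end{lemma}

\begin{proof}
Its equation has degree one in $x_0$, with coprime coefficients, so it is irreducible. It has degree $p+1$ in $\PP^p$, so $\omega_\Phi$ is trivial. Up to sign, its non-zero partial derivatives are $w^p,x_1^p,\dots,x_{p-1}^p$, and their only common zero is a point of $\Phi$. A hypersurface of dimension at least two with an isolated singularity is normal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-bundle}]
By Lemma~\ref{lem-slice}, the variety $V$ is smooth. Call a \emph{chart} an open subset of some $W_i$, together with the generator $e_i$ and a function $t$ such that $\delta_i(t)=1$. The charts cover $W$. We re-index so that $i$ runs over all charts, and write $t_i$ for the function, $h_i=t_i^p$, and $V_i\subset V$ for the corresponding open set.

On an overlap, we have $\delta_i(t_j)=g_{ij}^{p+1}$. So there is a function $c_{ij}$ on $V_i\cap V_j$ with
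\begin{equation}\label{eq-trans}
t_j=g_{ij}^{p+1}t_i+c_{ij},\qquad h_j=g_{ij}^{p(p+1)}h_i+c_{ij}^p .
\end{equation}
Thus $1$ and $t_i$ span a subbundle $\cE_0\subset q_*\OO_W$ of rank two, with $\det\cE_0\simeq N_V^{p+1}$. Set
\[
\cE:=\cE_0\oplus(N_V^p)^{\oplus(p-1)},\qquad \psi\colon P:=\operatorname{Proj}_V\operatorname{Sym}\cE\to V .
\]
The bundle $\cE$ has rank $p+1$ and determinant $N_V^{p^2+1}$. Over $V_i$, let $x_0$ and $w_i$ be the sections $1$ and $t_i$ of $\cE_0$, and let $x_{1,i},\dots,x_{p-1,i}$ be the generators $e_i^p$ of the other summands. These are homogeneous coordinates on $\psi^{-1}(V_i)\simeq V_i\times\PP^p$, and
\[
w_j=g_{ij}^{p+1}w_i+c_{ij}x_0,\qquad x_{l,j}=g_{ij}^p\,x_{l,i}.
\]
Consider the local sections
\begin{equation}\label{eq-G}
G_i:=x_0\,(w_i^p-h_ix_0^p)-\sum_{l=1}^{p-1}x_{l,i}^{p+1}
\end{equation}
of $\operatorname{Sym}^{p+1}\cE$. By \eqref{eq-trans}, we have $G_j=g_{ij}^{p(p+1)}G_i$. So they define a divisor
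\[
X\in\left|\OO_P(p+1)\otimes\psi^*N_V^{-p(p+1)}\right| .
\]
Let $\phi\colon X\to V$ be the projection.

Over a closed point $v\in V_i$, the substitution $w=w_i-h_i(v)^{1/p}x_0$ identifies the fiber of $\phi$ with $\Phi$. In particular, $X$ contains no fiber of $\psi$, so $\phi$ is flat. Its closed fibers are integral by Lemma~\ref{lem-Phi}, so $\phi_*\OO_X=\OO_V$ and $X$ is connected.

We check that $X$ is smooth. On $V_i\times\mathbb{A}^{p+1}$, we have
\[
dG_i=(w_i^p-h_ix_0^p)\,dx_0-x_0^{p+1}\,dh_i-\sum_{l=1}^{p-1}x_{l,i}^p\,dx_{l,i}.
\]
By Lemma~\ref{lem-slice}, the form $dh_i$ has no zeros. So at a zero of $dG_i$, the coordinates $x_0$ and $x_{l,i}$ vanish, and then so does $w_i$. This proves (1).

Since $\omega_P\simeq\OO_P(-p-1)\otimes\psi^*(\omega_V\otimes\det\cE)$, adjunction gives
\[
\omega_X\simeq\phi^*\left(\omega_V\otimes N_V^{p^2+1-p(p+1)}\right)=\phi^*\left(\omega_V\otimes N_V^{1-p}\right).
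\]
This proves (2).

Assume now that the triple is unimodular, and set $M=\omega_V\otimes N_V^{1-p}$. The foliation is identified with $N^{-(p+1)}$ by $\delta_i\mapsto e_i^{-(p+1)}$, so Proposition~\ref{pro-can} yields
\[
q^*M\simeq\omega_W\otimes N^{p^2-1}\otimes N^{1-p}=\omega_W\otimes N^{p(p-1)}.
\]
Let $s$ be the generator of this line bundle given by Definition~\ref{def-triple}. Take a small chart on which $s=\eta\otimes e_i^{p(p-1)}$ with $\Lie_{\delta_i}\eta=0$, and complete $h_i$ to local coordinates $h_i,y_2,\dots,y_n$ on $V$. Then $t_i,y_2,\dots,y_n$ are local coordinates on $W$, in which $\delta_i=\partial/\partial t_i$. Writing $\eta=a\,dt_i\wedge dy_2\wedge\dots\wedge dy_n$, we get $\delta_i(a)=0$. By the local formula in Proposition~\ref{pro-can}, the section $s$ is the pullback of the rational section
\[
(a\,dh_i\wedge dy_2\wedge\dots\wedge dy_n)\otimes e_i^{1-p}
\]
of $M$. This rational section has neither zeros nor poles, since $s$ has none. Hence $M$ is trivial, and so is $\omega_X\simeq\phi^*M$.
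\end{proof}

\begin{remark}
At its singular point, $\Phi$ is defined by $w^p-\sum x_l^{p+1}$, which lies in the Frobenius power of the maximal ideal. So $\Phi$ is not $F$-pure, in accordance with \cite{Ej19}.
\end{remark}

\section{Construction of additive triples}\label{sec-cons}

Fix a supersingular elliptic curve $C$ over $k$. A non-zero invariant vector field on $C$ has vanishing $p$-th power. On $C^r$, the factors thus provide a basis of commuting invariant vector fields with vanishing $p$-th powers. They preserve the invariant volume forms.

\subsection{A triple acting on an abelian factor}\label{ssec-MB}

Let $e\ge1$ and $m=p(p-1)e-1$. Let $z_0,\dots,z_m$ be homogeneous coordinates on $\PP^m$, and let $\partial_0,\dots,\partial_m$ be the above basis of vector fields on $A=C^{m+1}$. On $W=\PP^m\times A$, let $N$ be the pullback of $\OO(e)$, with the generators $e_i=z_i^e$ on $\{z_i\neq0\}$. Set
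\[
\delta=\sum_{a=0}^m z_a^{(p+1)e}\,\partial_a .
\]

\begin{proposition}\label{pro-MB}
The triple $(W,N,\delta)$ is additive, free and unimodular. Its quotient admits a fibration $\pi\colon V\to\PP^m$ with $N_V=\pi^*\OO(e)$.
\end{proposition}

\begin{proof}
The vector field $\delta_i=\sum_a(z_a/z_i)^{(p+1)e}\partial_a$ kills all functions pulled back from $\PP^m$, in particular the $g_{ij}$. Its terms commute and have vanishing $p$-th powers, so $\delta_i^p=0$. The coefficient of $\partial_i$ is $1$, so the triple is free.

Since $m+1=p(p-1)e$, the line bundle $\omega_W\otimes N^{p(p-1)}$ is trivial. On $\{z_0\ne0\}$, a global generator is $\eta\otimes e_0^{p(p-1)}$, where $\eta$ is the product of the standard volume form of $\mathbb{A}^m$ with an invariant volume form of $A$. It is preserved by $\delta_0$.

Finally, for $U\subset\PP^m$ open, the regular functions on $U\times A$ are those of $U$, and they are all killed by $\delta$. This gives the fibration $\pi$. The line bundles $N_V$ and $\pi^*\OO(e)$ are defined by the same cocycle.
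\end{proof}

\subsection{A canonically polarized quotient of projective space}\label{ssec-Y}

We now choose an integer $e\ge1$, and define $m$ by $2m=p^2(p-1)e$. We take $e$ so large that
\begin{equation}\label{eq-large}
m>p+1\quad\text{and}\quad(m-p-1)^2>2m-1 .
\end{equation}
Let $Z=\PP^{2m-1}$, with homogeneous coordinates
\[
(z_1,\dots,z_{2m})=(u_1,\dots,u_m,v_1,\dots,v_m).
\]
Let $N_Z=\OO(pe)$, with the generators $e_i=z_i^{pe}$ on $\{z_i\ne0\}$. Then
\begin{equation}\label{eq-KZ}
\omega_Z\simeq N_Z^{-p(p-1)}.
\end{equation}

Let $(\varphi_{ab})$ be a general $m\times m$ matrix of homogeneous forms of degree $(p+1)e$. It has rank at least $p+2$ at every point of $Z$. Indeed, having rank at most $p+1$ at a given point is a condition of codimension $(m-p-1)^2$, and this exceeds $\dim Z$ by \eqref{eq-large}. Consider the derivation
\[
D=\sum_{a=1}^m\psi_a\frac{\partial}{\partial v_a},\qquad\text{where}\quad\psi_a=\sum_{b=1}^m\varphi_{ab}^p\,u_b,
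\]
of the homogeneous coordinate ring. It raises degrees by $p(p+1)e$. So it defines a section $\theta$ of $T_Z\otimes N_Z^{p+1}$, whose local expressions are the vector fields $\theta_i=z_i^{-p(p+1)e}D$.

\begin{proposition}\label{pro-Y}
The triple $(Z,N_Z,\theta)$ is additive. Its quotient $Y$ is $\QQ$-factorial and terminal, and $K_Y$ is ample.
\end{proposition}

\begin{proof}
We have $D(u_b)=0$, $D(v_a)=\psi_a$ and $D(\psi_a)=0$. So the derivation $D^p$ kills all the variables, and is zero. The factors $z_i^{-p(p+1)e}$ and the transition functions $(z_j/z_i)^{pe}$ are $p$-th powers. Hence the triple is additive.

Let $I$ be the ideal of zeros of $\theta$, and let $z$ be a closed point of its zero locus. Suppose first that some $u_b$ is non-zero at $z$, say $u_1$. In the affine chart $u_1=1$, the ideal $I$ contains the functions $\psi_a$, and
\[
d\psi_a=\sum_{b\ge2}\varphi_{ab}^p\,du_b .
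\]
Deleting a column lowers the rank of a matrix by at most one, so these differentials span a space of dimension at least $p+1$ at $z$.

Suppose next that all the $u_b$ vanish at $z$, and say $v_1\neq0$. In the chart $v_1=1$, the ideal $I$ contains the functions $\psi_a-v_a\psi_1$ for $a\ge2$. Since $\psi_1(z)=0$, their differentials at $z$ are $d\psi_a-v_a\,d\psi_1$. Together with $d\psi_1$, they span the same space as $d\psi_1,\dots,d\psi_m$, which has dimension at least $p+2$.

In both cases, $I$ contains $p+1$ functions with independent differentials at $z$. In particular, $\theta$ does not vanish along any divisor, so the associated foliation is isomorphic to $N_Z^{-(p+1)}$. By Lemma~\ref{lem-terminal}, the quotient $Y$ is $\QQ$-factorial and terminal. By Proposition~\ref{pro-can}, applied away from the zeros of $\theta$, and by \eqref{eq-KZ}, the pullback of $K_Y$ to $Z$ is the class of
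\[
\omega_Z\otimes N_Z^{p^2-1}\simeq N_Z^{p-1}.
\]
As $Z\to Y$ is finite and surjective, $K_Y$ is ample.
\end{proof}

\subsection{Removing the zeros}\label{ssec-free}

We keep the notations of \S\ref{ssec-Y}. Let $A=C^{2m}$, with its basis of vector fields $\partial_1,\dots,\partial_{2m}$. On $W=Z\times A$, let $N$ be the pullback of $N_Z$, with the same generators, and set
\[
\delta=\theta+\sum_{j=1}^{2m}z_j^{p(p+1)e}\,\partial_j .
\]

\begin{proposition}\label{pro-free}
The triple $(W,N,\delta)$ is additive, free and unimodular. The projection $W\to Z$ induces a fibration $\pi\colon V\to Y$ between the quotients.
\end{proposition}

\begin{proof}
We have $\delta_i=\theta_i+\sum_j(z_j/z_i)^{p(p+1)e}\partial_j$. The coefficients of the $\partial_j$ are $p$-th powers, so all the terms commute. Each has vanishing $p$-th power, hence $\delta_i^p=0$. The transition functions are $p$-th powers as well, so the triple is additive. It is free because the coefficient of $\partial_i$ in $\delta_i$ is $1$.

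By \eqref{eq-KZ}, the line bundle $\omega_W\otimes N^{p(p-1)}$ is trivial. In the chart $u_1=1$, a global generator is $\eta\otimes e_1^{p(p-1)}$, where $\eta$ is the product of the standard volume form of $\mathbb{A}^{2m-1}$ with an invariant volume form of $A$. There we have
\[
\Lie_{\delta_1}\eta=\Big(\sum_{a=1}^m\frac{\partial\psi_a}{\partial v_a}\Big)\eta=0,
\]
so the triple is unimodular.

For $U\subset Z$ open, the regular functions on $U\times A$ are those of $U$, and $\delta$ acts on them as $\theta$ does. So $\OO_V(U\times A)=\OO_Y(U)$. This defines $\pi$ and shows that $\pi_*\OO_V=\OO_Y$.
\end{proof}

\section{Application to the Demailly--Peternell--Schneider questions}\label{sec-app}

\subsection{Total spaces with trivial canonical bundle}

\begin{proof}[Proof of Theorem~\ref{thm-smooth}]
Apply Theorem~\ref{thm-bundle} to the triple of Proposition~\ref{pro-MB}, and set $Y=V$ and $f=\phi$. Then $X$ and $Y$ are smooth, $\omega_X$ is trivial, and
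\[
\omega_Y\simeq N_V^{p-1}=\pi^*\OO_{\PP^m}((p-1)e).
\]
Since $\pi$ is a fibration, $\omega_Y$ is globally generated and $\kappa(Y)=m\ge1$. In particular, $K_Y$ is linearly equivalent to a non-zero effective divisor, so $-K_Y$ is not pseudoeffective.
\end{proof}

\begin{example}
In this construction, $\dim Y=2m+1$ and $\dim X=2m+p$. For $p=2$ and $e=1$, we obtain a smooth fourfold with trivial canonical bundle, fibered in cuspidal cubics over a smooth threefold of Kodaira dimension one.
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Apply Theorem~\ref{thm-bundle} to the triple of Proposition~\ref{pro-free}. We obtain a commutative diagram
\[
\xymatrix@=2em{ & W=Z\times A \ar[d] \ar[r] & Z \ar[d] \\ X \ar[r]^{\phi} & V \ar[r]^{\pi} & Y }
\]
in which $X$ is smooth and $\omega_X$ is trivial. The composition $f=\pi\circ\phi$ is a fibration. This proves (1), and (2) is Proposition~\ref{pro-Y}.

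For (3), Lemma~\ref{lem-slice} provides a dense open set $Z^\circ\subset\{z_1\ne0\}$ and a function $t$ on it with $\theta_1(t)=1$. Let $Y^\circ\subset Y$ be the image of $Z^\circ$, and let $V^\circ=\pi^{-1}(Y^\circ)$. The same function satisfies $\delta_1(t)=1$ on $Z^\circ\times A$. By Lemma~\ref{lem-slice}, both $Z^\circ\to Y^\circ$ and $Z^\circ\times A\to V^\circ$ are obtained by adjoining a $p$-th root of $h=t^p$. Hence
\[
Z^\circ\times A\simeq V^\circ\times_{Y^\circ}Z^\circ,
\]
and every closed fiber of $V^\circ\to Y^\circ$ is isomorphic to $A$.

Moreover, $(Z^\circ\times A,e_1,t)$ is a chart in the sense of Section~\ref{sec-bundle}, and the coefficients of the corresponding equation \eqref{eq-G} are functions on $Y^\circ$. This equation defines a hypersurface $X'\subset Y^\circ\times\PP^p$, whose closed fibers over $Y^\circ$ are isomorphic to $\Phi$, and
\[
f^{-1}(Y^\circ)\simeq V^\circ\times_{Y^\circ}X'.
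\]
So the closed fibers of $f$ over $Y^\circ$ are isomorphic to $A\times\Phi$.
\end{proof}

\subsection{Fano total spaces}

\begin{proof}[Proof of Theorem~\ref{thm-fano}]
Let $n=2p+1$. For a subspace $U\subset k^n$, let $U^{(p)}$ be the subspace obtained by raising all coordinates to the $p$-th power. Let $G$ be the variety of flags $U\subset U'\subset k^n$ of dimensions $p-1$ and $p+1$, with tautological bundles $S\subset S'$. We write $\Fr$ for the absolute Frobenius.

Let $X\to G$ be the bundle of lines in $\Fr^*(S'/S)$, and let $Y\to\Gr(p-1,n)$ be the bundle of lines in $\Fr^*(\OO^n/S)$. Both are smooth projective varieties. Their points are
\[
X=\{(U,\Lambda,U')\mid U^{(p)}\subset\Lambda\subset U'^{(p)}\},\qquad Y=\{(U,\Lambda)\mid U^{(p)}\subset\Lambda\},
\]
where $\dim\Lambda=p$. Let $f\colon X\to Y$ be the morphism forgetting $U'$. Let $g\in\mathrm{GL}_n(k)$ act naturally on $U$ and $U'$, and act on $\Lambda$ through the matrix of $p$-th powers of its entries. Then $f$ is equivariant, and the action is transitive on the closed points of $Y$. So $f$ is surjective, and it is flat by generic flatness.

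We show that $f$ is a fibration. Each closed fiber is homeomorphic to a projective space, so the finite part of the Stein factorization is purely inseparable. If it were not an isomorphism, some $b\in k(Y)\setminus k(Y)^p$ would be a $p$-th power in $k(X)$. We would then have $db\ne0$ and $f^*db=0$. To exclude this, it suffices to see that, for every closed point $y=(U,\Lambda)$, the spaces $df(T_xX)$ with $x\in f^{-1}(y)$ span $T_yY$. Each of them surjects onto the tangent space of $\Gr(p-1,n)$, because $X\to\Gr(p-1,n)$ is smooth. Moreover, $f$ embeds the fiber of $X\to G$ through $x$ as the line $\PP(U'^{(p)}/U^{(p)})$ in the fiber $\PP(k^n/U^{(p)})$ of $Y\to\Gr(p-1,n)$. As $x$ varies, we get all the lines through $y$ in that fiber. This proves the claim.

Let $H_1,H_2,H_3$ be the Pl\"ucker classes of $U,\Lambda,U'$. On both $X$ and $Y$, the tautological line bundle $\Lambda/\Fr^*S$ has class $pH_1-H_2$. We have $-K_G=(p+1)H_1+(p+2)H_3$ and $-K_{\Gr(p-1,n)}=nH_1$. The canonical bundle formula for projective bundles gives
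\begin{align*}
-K_X&=(p+1)H_1+(p+2)H_3+p(H_1-H_3)-2(pH_1-H_2)\\
&=H_1+2H_2+2H_3,\\
-K_Y&=(2p+1)H_1+pH_1-(p+2)(pH_1-H_2)\\
&=(1+p-p^2)H_1+(p+2)H_2 .
\end{align*}
As $X$ embeds in the product of the three Grassmannians, it is Fano.

The projection $Y\to\Gr(p,n)$ is surjective, with fibers of dimension $p-1$ on which $H_1$ is ample. Set $s=\dim\Gr(p,n)$ and $\gamma=H_2^s\cdot H_1^{p-2}$. This curve class is a product of nef divisors, so it is non-negative on pseudoeffective divisors. We have $H_2\cdot\gamma=0$ and $H_1\cdot\gamma>0$. Since $1+p-p^2<0$, we get $-K_Y\cdot\gamma<0$.
\end{proof}

\subsection{Subadditivity of the Kodaira dimension}
We end with the consequence announced in the introduction. We define the Kodaira dimension of the generic fiber $X_\eta$ of a fibration as the Iitaka dimension of its dualizing sheaf.

\begin{corollary}\label{cor-iitaka}
For every $c>0$, there is a flat fibration $f\colon X\to Y$ of relative dimension $p-1$ between smooth projective varieties, with integral fibers and with $\omega_X\simeq\OO_X$, such that
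\[
\kappa(X_\eta)+\kappa(Y)-\kappa(X)\ge c .
\]
\end{corollary}

\begin{proof}
Take the fibration of Theorem~\ref{thm-smooth} with $m\ge c$. Since $\omega_X$ is trivial, so is $\omega_{X_\eta}$. Hence $\kappa(X)=\kappa(X_\eta)=0$, while $\kappa(Y)=m$.
\end{proof}

\end{document}
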